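\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\Cy}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}{-\!\!\!\!\!\!\int}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\fin}{\hfill$\diamondsuit$\medskip}

\title{$C^\alpha$ regularity of weak solutions of ultraparabolic equations\\ with an arbitrary incompressible drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study degenerate parabolic equations with a measurable diffusion matrix and a divergence free drift, without any bracket or sector condition. We prove that a scale invariant H\"older estimate for one diffusion matrix implies the same estimate for all of them. If it also holds for the adjoint, then a Harnack inequality and two-sided bounds of Aronson type follow. We apply this to Kolmogorov equations with drifts of critical H\"older size, and to kinetic equations with measurable transport fields, where we find a necessary and sufficient condition. Scale invariance is needed: under the nondegeneracy condition of the velocity averaging lemmas, weak solutions can be discontinuous.
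\end{abstract}

{\small {\bf Keywords:} Ultraparabolic equations, $C^\alpha$ regularity, Harnack inequality, Aronson bounds}

{\small {\bf Mathematics Subject Classification.} 35K70, 35H10, 35B65, 35K08}

\section{Introduction}

The model ultraparabolic equation is Kolmogorov's equation
\[
\partial_tu+v\cdot\nabla_yu=\Delta_vu .
\]
Diffusion acts on $v$ alone, and the drift carries regularity to the other variables. We ask for which drifts this regularity survives when $\Delta_v$ is replaced by an operator with bounded measurable coefficients.

For linear drifts the answer is known. Pascucci--Polidoro \cite{PP} proved local boundedness. Wang--Zhang \cite{WZ09,WZ17} proved H\"older continuity, in \cite{WZ17} with unbounded lower order terms. The Harnack inequality is due to Golse--Imbert--Mouhot--Vasseur \cite{GIMV} in the kinetic case and to Anceschi--Rebucci \cite{AR} for general Kolmogorov operators. Certain differentiable nonlinear drifts were treated by Wang--Zhang \cite{WZ3} and Zhu \cite{Zhu}, and smooth H\"ormander systems were studied by Citti--Manfredini--Sire \cite{CMS}. The work closest to ours is that of Dietert--Hirsch \cite{DH}. They derive a weak Harnack inequality from assumed $L^p$ estimates for a smooth comparison problem and its dual, together with cut-off functions that are transported by the drift.

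In this paper we consider on $\R^{N+1}$ the equation
\begin{equation}\label{eq}
L_Au\equiv Yu+D^*(ADu)=0,\qquad Y=\partial_t+b(x,t)\cdot\nabla,\qquad Du=(X_1u,\dots,X_mu).
\end{equation}
Here the $X_i$ are vector fields on $\R^N$, possibly depending on $t$, and $D^*$ is the formal adjoint of $D$. We write $z=(x,t)$, $z'=(x',t')$, and assume the following.

\medskip
$({\bf H_1})$ The matrix $A(x,t)$ is measurable, $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ for $\xi\in\R^m$.

\medskip
$({\bf H_2})$ $\dv b=0$, and one of the following holds. (a) The fields $b$ and $X_i$ are measurable, Lipschitz in $x$ uniformly in $t$, and bounded at $x=0$. (b) $x=(v,y)$, $D=\nabla_v$ and $Y=\partial_t+b(v)\cdot\nabla_y$ with $b\in L^\infty_{\rm loc}$.

\medskip
$({\bf H_3})$ We are given $K\geq1$, $R\in(0,\infty]$ and a symmetric quasi-distance $\varrho$ on $\R^{N+1}$, with triangle constant $K$, which defines the usual topology. For $r\le R$ its balls $\B_r(z)$ are bounded Borel sets,
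\[
|\B_r(z)|\le K|\B_{r/2}(z)|,\qquad \B_r(z)\subset\{|t'-t|<r^2\},
\]
and $\B_r(z)$ contains points with $t'<t-r^2/K$ and points with $t'>t+r^2/K$.

\medskip
Assumption $({\bf H_2})$ serves only to justify the energy identities. No bound on $b$ or $X_i$ enters the constants of the main theorem. Assumption $({\bf H_3})$ says that the balls are doubling and are labelled by the square root of their duration. Their shape is free.

\begin{defn}
A weak solution in an open set $\Omega$ is a function $u$ with $u,Du\in L^2_{\rm loc}(\Omega)$ which satisfies \eqref{eq} in the sense of distributions. We say that $L_A$ has property {\rm (Osc)} if there is $\theta\in(0,1)$ such that
\[
\osc_{\B_{\theta r}(z)}u\le\frac12\osc_{\B_r(z)}u
\]
for all $z$, all $r\le R$ and all bounded weak solutions in $\B_r(z)$.
\end{defn}

Put $V(z,r)=|\B_r(z)|/r^2$. If $L_A$ and its adjoint $L_A^*=-Y+D^*A^TD$ have property (Osc), then $L_A$ has a continuous fundamental solution $\Gamma_A(z,z')$ for $0<t-t'\le cR^2$ (see Section 4). We normalize it by
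\[
\widehat\Gamma_A(z,z')=\sqrt{V(z,r)V(z',r)}\;\Gamma_A(z,z'),\qquad r=\sqrt{t-t'} .
\]
The main result is as follows.

\begin{thm}\label{main}
Assume $({\bf H_2})$ and $({\bf H_3})$. Suppose that $L_{A_0}$ has property {\rm (Osc)}, with constant $\theta$, for one matrix $A_0$ satisfying $({\bf H_1})$. There are $C,c,\alpha>0$, depending only on $K,\theta,\Lambda$, such that the following holds for every $A$ satisfying $({\bf H_1})$.

{\rm (i)} $L_A$ has property {\rm (Osc)}, and every weak solution in $\B_r(z)$, $r\le R$, satisfies
\begin{equation}\label{holder}
\osc_{\B_\rho(z)}u\le C\Big(\frac\rho r\Big)^\alpha\Big(\av_{\B_r(z)}u^2\Big)^{1/2},\qquad \rho\le cr .
\end{equation}

\noindent If $L_{A_0}^*$ also has property {\rm (Osc)} with constant $\theta$, then moreover:

{\rm (ii)} For all $z,z'$ with $0<t-t'\le cR^2$,
\[
c\,\widehat\Gamma_{A_0}(z,z')^{C}\le\widehat\Gamma_A(z,z')\le C\,\widehat\Gamma_{A_0}(z,z')^{c}.
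\]

{\rm (iii)} For $\delta>0$ there is $M=M(\delta,K,\theta,\Lambda)$ such that, if $t_2-t_1=r^2$, $Mr\le R$ and $\widehat\Gamma_{A_0}(z_2,z_1)\ge\delta$, then every non-negative weak solution in $\B_{Mr}(z_1)$ satisfies
\[
\sup_{\B_{r/M}(z_1)}u\le M\inf_{\B_{r/M}(z_2)}u .
\]
\end{thm}

\begin{rem}\rm
For the heat operator, (i)--(iii) are the theorems of De Giorgi--Nash \cite{DG,Nash}, Aronson \cite{Ar} and Moser \cite{Mo}. For symmetric diffusions, the stability of the parabolic Harnack inequality is due to Grigor'yan \cite{Gr} and Saloff-Coste \cite{SC}, and for general time scalings to Barlow--Bass--Kumagai \cite{BBK}. Lierl--Saloff-Coste \cite{LS} allow an antisymmetric part that is controlled by the energy. The drift of an ultraparabolic equation is not controlled by the energy, and Theorem \ref{main} needs no such control.
\end{rem}

We give two applications to drifts that are too rough for commutator methods. For the first, write $x=(x^0,\dots,x^\kappa)$ with $x^j\in\R^{m_j}$ and $\kappa\geq1$, and let $D=\nabla_{x^0}$. Let $(Bx)^0=0$ and $(Bx)^j=B_jx^{j-1}$, where $B_j$ has rank $m_j$. We take $b=Bx+U(x,t)$, where
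\begin{equation}\label{crit}
|U^j(x,t)-U^j(\bar x,t)|\le\Lambda\sum_{i\ge j}\Big(|x^i-\bar x^i|^{\frac{(2j-1)_+}{2i+1}}+|x^i-\bar x^i|\Big),\qquad 0\le j\le\kappa .
\end{equation}
Put $\|x\|=\max_j|x^j|^{1/(2j+1)}$, let $\gamma_z$ be the integral curve of $b$ through $z$, and let
\[
\Cy_r(z)=\{z':\ |t'-t|<r^2,\ \|x'-\gamma_z(t')\|<r\}.
\]

\begin{thm}\label{chain}
Assume $({\bf H_1})$, $({\bf H_2})${\rm(a)} and \eqref{crit}. Then \eqref{holder} holds with $\Cy$ in place of $\B$ for $r\le R$. If $Mr\le R$ and $u\geq0$ is a weak solution in $\Cy_{Mr}(z)$, then
\[
u\big(\gamma_z(t-r^2),t-r^2\big)\le Mu(z).
\]
All constants, including $R$ and $M$, depend only on $B$ and $\Lambda$.
\end{thm}

For instance, for $\partial_tu+(v+U(y,t))\cdot\nabla_yu=\dv_v(A\nabla_vu)$ the estimates depend on $U$ only through its $L^\infty_tC^{1/3}_y$ seminorm, which may be large. For $j\ge1$ the exponents in \eqref{crit} are the scale invariant ones. They are the thresholds of Chaudru de Raynal--Menozzi \cite{CM}, whose positive results for the associated stochastic equations require strictly larger exponents.

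The second application concerns
\begin{equation}\label{shear}
\partial_tu+b(v)\cdot\nabla_yu=\dv_v(A\nabla_vu),\qquad b\in L^\infty_{\rm loc}(\R^m;\R^n).
\end{equation}
For a ball $O=O_r(v)\subset\R^m$, let $b_O$ be the mean of $b$ on $O$ and let $N_O(\xi)=\osc_O\xi\cdot b$. The cylinders determined by the speed of propagation are
\[
\Cy_r(z)=\big\{v'\in O,\ |t'-t|<r^2,\ |\xi\cdot(y'-y-(t'-t)b_O)|<r^2N_O(\xi)\ \text{for all }\xi\ne0\big\}.
\]

\begin{thm}\label{transport}
Suppose that $0<N_{2O}(\xi)\le\Lambda N_O(\xi)$ for all $\xi\neq0$ and all balls of radius at most $1$. The following are equivalent.

{\rm (a)} Equation \eqref{shear} has property {\rm (Osc)} in the cylinders $\Cy_r$, $r\le1$, for one $A$ satisfying $({\bf H_1})$.

{\rm (b)} It has this property for every such $A$.

{\rm (c)} There is $c_0>0$ such that, for all $\xi$ and all balls $O$ of radius $r\le1$,
\[
\sup\Big\{\Big|\av_O\phi\,\xi\cdot(b-b_O)\Big|:\ \phi\in C_c^1(O),\ |\nabla\phi|\le1/r\Big\}\ge c_0N_O(\xi).
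\]
In this case all three conclusions of Theorem \ref{main} hold.
\end{thm}

By compactness of their normalized rescalings, all bi-Lipschitz and all quasisymmetric homeomorphisms of $\R^m$ satisfy the hypothesis and (c). On the line these include functions with $b'=0$ almost everywhere.

It is natural to expect that the scale invariant hypothesis could be replaced by a gain of derivatives. For \eqref{shear} the usual condition for such a gain is that of the velocity averaging lemmas: for some $C,\beta>0$,
\begin{equation}\label{ND}
\big|\{|v|<1:\ |\tau+\xi\cdot b(v)|\le\delta\}\big|\le C\delta^\beta\qquad(\tau\in\R,\ |\xi|=1,\ \delta>0).
\end{equation}
Zhu \cite{Zhu} proved local boundedness under \eqref{ND}, and H\"older continuity under stronger assumptions. Condition \eqref{ND} does not even give continuity.

\begin{thm}\label{counter}
For every integer $k\ge2$ and every $\eps>0$ there are $b\in C^k(\R^3;\R^3)$ satisfying \eqref{ND} and a symmetric measurable matrix $A(y,t)$ with $|A-I|\le\eps$, such that \eqref{shear} has a bounded weak solution near the origin whose essential oscillation in every neighbourhood of the origin is at least $1$.
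\end{thm}

The main idea of the proof of Theorem \ref{main} is to build every test function from the equation with matrix $A_0$. Comparison with a model operator goes back to \cite{PP}. Cut-off functions are obtained from a resolvent, as in Andres--Barlow \cite{AB} in the symmetric case. For the lower bound we use Kruzhkov's $G$-function \cite{Kr}, as in \cite{WZ17}, and a dual solution, as in \cite{DH}. The new step is to test with the product of a forward and a backward solution. The drift then cancels, and the remaining errors are entropy dissipations of Nash's type \cite{Nash}. No Poincar\'e inequality or covering argument is needed.

Section 2 collects preliminary facts. Section 3 contains the cut-off functions, the $L^\infty$ estimate and the lower bound. The four theorems are proved in Section 4, and the appendix justifies the chain rule.

\section{Preliminary results}

By Mac\'ias--Segovia \cite{MS}, every quasi-distance is equivalent to one for which some power is a metric, with constants depending only on $K$. We may take it larger than the original one. Then $({\bf H_3})$ and (Osc) persist with other constants. So we assume that $\varrho^a$ is a metric, where $0<a\le1$.

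Until the end of the proof of Theorem \ref{main}, constants depend only on $K,\theta,\Lambda$, and all radii are at most a small multiple of $R$. Doubling gives $\nu>0$ with
\begin{equation}\label{vol}
V(z',\rho)\ge c(\rho/r)^\nu V(z,r)\qquad\text{for }z'\in\B_r(z),\ \rho\le r .
\end{equation}
When a ball $\B_r(z_0)$ is fixed, we write $\B^\lambda=\B_{\lambda^{1/a}r}(z_0)$ for $0<\lambda\le1$. If $\lambda<\lambda'$, then
\begin{equation}\label{gap}
\B_\rho(z)\subset\B^{\lambda'}\quad\text{for }z\in\B^\lambda,\qquad\text{where }\rho=(\lambda'-\lambda)^{1/a}r .
\end{equation}
The $s$-slice of a set $\Omega\subset\R^{N+1}$ is $\{x:(x,s)\in\Omega\}$. We recall a standard iteration lemma.

\begin{lemma}[\cite{GG}]\label{iter}
Let $e\geq0$ be bounded on $[\lambda_0,\lambda_1]$, and let $e(\lambda)\le\vartheta e(\lambda')+J(\lambda'-\lambda)^{-q}$ whenever $\lambda<\lambda'$, where $0\le\vartheta<1$ and $q>0$. Then $e(\lambda_0)\le C(\vartheta,q)J(\lambda_1-\lambda_0)^{-q}$.
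\end{lemma}

The next two lemmas are proved in the appendix. Repeated indices are summed, and subscripts on $\Phi$ denote derivatives.

\begin{lemma}[Chain rule]\label{rule}
Let $Yu_i+D^*F_i=f_i$ in an open set, with $u_i,Du_i,F_i,f_i\in L^2_{\rm loc}$ for $i=1,\dots,l$. Then each $u_i$ is locally continuous in time with values in $L^2$. If $\Phi\in C^2(\R^l)$ has bounded second derivatives, then
\begin{equation}\label{local}
Y\Phi(u)+D^*(\Phi_iF_i)=\Phi_if_i-\Phi_{ij}F_i\cdot Du_j .
\end{equation}
Moreover,
\begin{equation}\label{ddt}
\frac d{dt}\int\Phi(u)\,dx=\int\big(\Phi_if_i-\Phi_{ij}F_i\cdot Du_j\big)dx
\end{equation}
if all terms in \eqref{local} have compact support in $x$, or if all the data are globally square integrable, $\Phi(0)=0$ and $\nabla\Phi(0)=0$.
\end{lemma}

By approximation we also use \eqref{ddt} when $\Phi$ involves the function $s_+^2$. From now on $L_0=L_{A_0}$.

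\begin{lemma}[Cauchy problem]\label{cauchy}
For $s\in\R$ and $f\in L^2(\R^N)$ there is a unique $h=P_sf\in C([s,\infty);L^2)$ with $Dh\in L^2$, $L_0h=0$ and $h(s)=f$. The map $f\mapsto h(t)$ preserves positivity and contracts $L^1$ and $L^\infty$. Its adjoint solves the backward problem for $L_0^*$. Duhamel's formula holds for sources in $L^2$.
\end{lemma}

\section{Some technical lemmas}

Throughout this section $L_0$ has property (Osc). We first derive bounds for $P_s$.

\begin{lemma}\label{model}
{\rm (a)} A bounded solution of $L_0u=0$ in $\B_r(z)$ is continuous, and
\begin{equation}\label{mv}
\osc_{\B_\rho(z)}u\le C\Big(\frac\rho r\Big)^\alpha\osc_{\B_r(z)}u\quad(\rho\le r),\qquad \sup_{\B_{r/2}(z)}|u|\le C\av_{\B_r(z)}|u| .
\end{equation}
{\rm (b)} Let $f\in L^1$, $0\le f\le1$, $z=(x,t)$ and $t-s=r^2$. Then
\begin{equation}\label{diag}
P_sf(z)\le C\|f\|_1/V(z,r).
\end{equation}
If $f$ equals a constant $e\in\{0,1\}$ on the $s$-slice of $\B_\rho(z)$, then
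\begin{equation}\label{tight}
|P_sf(z)-e|\le C(r/\rho)^3,
\end{equation}
and in the case $e=0$,
\begin{equation}\label{tail}
P_sf(z)\le C\,\frac r\rho\,\frac{r^2\|f\|_1}{|\B_\rho(z)|}.
\end{equation}
\end{lemma}

\pf Iteration of (Osc) gives continuity and the first inequality in \eqref{mv}. For $z'\in\B^\lambda$ and $\rho$ as in \eqref{gap}, two applications of (Osc) give
\[
|u(z')|\le\av_{\B_{\theta^2\rho}(z')}|u|+\frac12\sup_{\B^{\lambda'}}|u| .
\]
The second inequality follows from \eqref{vol} and Lemma \ref{iter}. It implies \eqref{diag}, because $\B_r(z)$ lies after time $s$ and the integral of $P_sf$ over it is at most $2r^2\|f\|_1$.

Next let $u\ge0$ be a bounded solution in $\B_\rho(z)$ which vanishes before time $s=t-r^2$. We claim that
\begin{equation}\label{vanish}
u(z)\le C(r/\rho)^3\sup_{\B_\rho(z)}u .
\end{equation}
Put $M=\sqrt K/\theta$. Let $t'\le t$ and $\B=\B_{Mr}(z')\subset\B_\rho(z)$, and let $\mu$ be the supremum of $u$ on the part of $\B$ up to time $t'$. After time $t'$ replace $u$ by $P_{t'}((u\one_\B)(t'))$. This gives a solution in $\B$ with values in $[0,\mu]$. By $({\bf H_3})$ it vanishes somewhere in $\B_{\theta Mr}(z')$, so $u(z')\le\mu/2$.

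Let $\mu_j$ be the supremum of $u$ on $\B_{j^{1/a}Mr}(z)$ up to time $t$. We have shown that $\mu_j\le\mu_{j+1}/2$ as long as $j+1\le(\rho/Mr)^a$. This gives a factor $C\exp(-c(\rho/r)^a)$ and proves \eqref{vanish}.

Now $|P_sf-e|$, extended by zero before time $s$, is a solution in $\B_\rho(z)$. So \eqref{vanish} gives \eqref{tight}. If $e=0$, then \eqref{mv} bounds it by $C\rho^2\|f\|_1/|\B_\rho(z)|$ on $\B_{\rho/2}(z)$, and \eqref{vanish} in that ball gives \eqref{tail}. \fin

In the next three lemmas a ball $\B_r(z_0)$ is fixed, $u$ is a weak solution of $L_Au=0$ in it, and $w=(u-k)_+$ with $k\in\R$.

\begin{lemma}[Cut-off functions]\label{cutoff}
Let $0<\lambda<\lambda'<1$ and $\Sigma=\B^{\lambda'}\setminus\B^\lambda$, and let $\rho$ be given by \eqref{gap}. There are $\zeta$ and $q$ with the following properties. The function $\zeta$ takes values in $[0,1]$, equals $1$ on $\B^\lambda$ and has compact support in $\B^{\lambda'}$. The function $q$ is integrable and vanishes outside $\Sigma$. Finally,
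\begin{equation}\label{CS}
|D\zeta|^2+|L_0\zeta|\le q,\qquad \int qw^2\le C\int_\Sigma\big(|Dw|^2+\rho^{-2}w^2\big).
\end{equation}
\end{lemma}

\pf Let $d(z)=\big((\varrho(z_0,z)/r)^a-\lambda\big)/(\lambda'-\lambda)$ and $\Sigma_0=\{\frac14<d<\frac34\}$. For $\tau>0$ put
\[
\phi(z)=\frac1\tau\int_{-\infty}^te^{-(t-s)/\tau}P_s\big(\one_{\Sigma_0}(s)\big)(z)\,ds .
\]
Then $0\le\phi\le1$, $D\phi\in L^2$ and $L_0\phi=(\one_{\Sigma_0}-\phi)/\tau$. On a ball of radius $8^{-1/a}\rho$, the function $d$ differs from its value at the centre by less than $\frac18$. So by \eqref{tight}, for $\tau=c\rho^2$ with $c$ small,
\[
\phi\ge\tfrac34\ \text{ where }\tfrac38\le d\le\tfrac58,\qquad \phi\le\tfrac14\ \text{ where }d\le\tfrac18\text{ or }d\ge\tfrac78 .
\]
Take a smooth $\Psi$ with values in $[0,1]$, equal to $0$ below $\frac14$ and to $1$ above $\frac34$. Put $\zeta=1$ where $d<\frac58$ and $\zeta=\Psi(\phi)$ where $d>\frac38$. With $\eta=(\phi-\frac14)_+$, formula \eqref{local} gives the first part of \eqref{CS} for $q=C(|D\eta|^2+\rho^{-2}\one_\Sigma)$.

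Let $w_\eps=\eps^{-1}\arctan(\eps w)$. The second derivative of $w_\eps^2$ with respect to $u$ is bounded by $C\one_{\{u>k\}}$. Apply \eqref{ddt} to $w_\eps^2\eta^2$ and integrate over all times. Keeping the term with two derivatives in $\phi$ on the left, we get
\[
\int w_\eps^2|D\eta|^2\le C\int_\Sigma\big(|Dw|^2+w_\eps|Dw||D\eta|+\rho^{-2}w_\eps^2\big).
\]
Absorb the middle term and let $\eps\to0$. \fin

Locally $\zeta$ is a smooth function of $\phi$, and $qw^2$ is integrable. The same truncation and dominated convergence therefore justify \eqref{ddt} for the expressions in $w$ and $\zeta$ used below.

\begin{lemma}[Energy estimate]\label{energy}
For $0<\lambda<\lambda'\le1$ and $\rho$ as in \eqref{gap},
\[
\int_{\B^\lambda}|Dw|^2\le C\rho^{-2}\int_{\B^{\lambda'}}w^2 .
\]
\end{lemma}

\pf Put $e(\mu)=\int_{\B^\mu}|Dw|^2$. Let $\lambda\le\mu<\mu'\le(\lambda+\lambda')/2$, and take $\zeta$ for the pair $\mu,\mu'$. Formula \eqref{ddt} for $w^2\zeta$ and \eqref{CS} give
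\[
e(\mu)\le C\int\big(w^2|L_0\zeta|+w|Dw||D\zeta|\big)\le C\big(e(\mu')-e(\mu)\big)+\frac{C}{(\mu'-\mu)^{2/a}r^2}\int_{\B^{\lambda'}}w^2 .
\]
Add $Ce(\mu)$ to both sides and use Lemma \ref{iter} with $\vartheta=C/(C+1)$. \fin

\begin{lemma}[$L^\infty$ estimate]\label{sup}
For $0<p\le2$,
\[
\sup_{\B_{r/2}(z_0)}u_+\le C_p\Big(\av_{\B_r(z_0)}u_+^p\Big)^{1/p}.
\]
\end{lemma}

\pf {\bf Step I: Comparison with $L_0$.} Take $\zeta$ from Lemma \ref{cutoff} and put
\[
I(t)=\int\big(\zeta^2|Dw|^2+qw^2\big)dx,\qquad J=\int I(t)\,dt+\int_\Sigma|Dw|^2 .
\]
The function $\omega=(u-k)\zeta$ satisfies $Y\omega+D^*F=f$, where
\[
F=\zeta ADu+(u-k)A_0D\zeta,\qquad f=(u-k)L_0\zeta-ADu\cdot D\zeta-A_0D\zeta\cdot Du .
\]
Fix $s$, and let $h=P_s((w\zeta)(s))\geq0$ and $Z=(\omega-h)_+$. Then $Z(s)=0$, $Z\le w$, and $u>k$ where $Z>0$. By \eqref{ddt} and the ellipticity of $A_0$,
\begin{align*}
\frac12\frac d{dt}\int Z^2dx&=\int_{\{Z>0\}}\big(Zf-(F-A_0Dh)\cdot(D\omega-Dh)\big)dx\\
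&\le C\int_{\{Z>0\}}\big(w|f|+|F|^2+|D\omega|^2\big)dx\le CI(t)+C\int\one_\Sigma|Dw|^2dx .
\end{align*}
The right side is independent of $s$, and its integral in time is at most $CJ$. Taking $s$ before the support of $\zeta$ gives $\sup_t\|(w\zeta)(t)\|_2^2\le CJ$.

Now take $s=t-\sigma^2r^2$ with $0<\sigma\le1$. By the Cauchy--Schwarz inequality, \eqref{diag} and \eqref{vol}, we have $h(t)^2\le C\sigma^{-\nu}J/V$ on $\B_r(z_0)$, where $V=V(z_0,r)$. Integrate the differential inequality from $s$ to $t$, and then integrate in $t$. This yields
\begin{equation}\label{gain}
\int_{\B^\lambda}(w-\ell)_+^2\le C\sigma^2r^2J\qquad\text{whenever }\ \ell\geq (C\sigma^{-\nu}J/V)^{1/2} .
\end{equation}

{\bf Step II: Iteration.} For $k>0$ let $k_n=k(1-2^{-n})$, $\lambda_n=2^{-a}+(1-2^{-a})2^{-n}$ and
\[
y_n=\frac1{k^2|\B_r(z_0)|}\int_{\B^{\lambda_n}}(u-k_n)_+^2 .
\]
Use Step I at level $k_n$, with $\lambda=\lambda_{n+1}$ and $\lambda'=(\lambda_n+\lambda_{n+1})/2$. Lemmas \ref{cutoff} and \ref{energy} give $J\le C^{n+1}k^2Vy_n$. So we may take $\ell=k_{n+1}-k_n$ and $\sigma^\nu=C_1^{n+1}y_n$ in \eqref{gain}, with $C_1$ large. We obtain
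\[
y_{n+1}\le C^{n+1}y_n^{1+2/\nu}.
\]
This also holds if $\sigma>1$, since $y_{n+1}\le y_n$. Hence $y_n\to0$ if $y_0\le c$, which is the case $p=2$.

For $p<2$, apply this case in the balls \eqref{gap}, write $u_+^2\le u_+^p(\sup_{\B^{\lambda'}} u_+)^{2-p}$, and use Young's inequality and Lemma \ref{iter}. \fin

The next lemma is the main step. It transfers positivity from $L_0$ to $L_A$ at the cost of a power.

\begin{lemma}[Lower bound]\label{lower}
Let $u\ge0$ be a weak solution of $L_Au=0$ in a ball $\Omega$. Let $u(s)\ge1$ on a subset $E$ of the $s$-slice of $\Omega$, and put $h=P_s\one_E$. Let $\B_\rho(z_0)\subset\Omega\cap\{t>s\}$ and $\eps>0$, and assume that

{\rm (1)} $h\ge4\eps$ on $\B_\rho(z_0)$;

{\rm (2)} $h\le\eps$ on $\Omega\cap\{s<t<t_0+\rho^2\}$ outside a smaller ball concentric with $\Omega$.

\noindent Then
\[
u\ge c\Big(\frac{\eps^2V(z_0,\rho)}{|E|}\Big)^C\qquad\text{on }\B_{\rho/2}(z_0).
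\]
The same holds without {\rm (2)} if $u\geq0$ solves the Cauchy problem for $L_A$ on $\R^N$ with $u(s)\in L^2$.
\end{lemma}

\pf Fix $\ell>0$ and a time $t_1$. Let $S$ be the $t_1$-slice of $\{u<\ell\}\cap\B_\rho(z_0)$, and suppose $|S|>0$. Let $g$ solve $L_0^*g=0$ for $t<t_1$ with $g(t_1)=\one_S$. Then $0\le g\le1$, and by duality
\[
\mu:=\int_Sh(t_1)=\int_Eg(s)\ge4\eps|S| .
\]
In the notation of Lemma \ref{rule}, the fluxes of $h$ and $g$ are $A_0Dh$ and $-A_0^TDg$. Therefore the two terms of \eqref{ddt} containing the mixed derivative $\Phi_{gh}$ always cancel.

{\bf Step I: Entropy bounds.} Let $\psi''(\xi)=-1/(\xi+\delta)$ and $\psi(0)=\psi(1)=0$, so that $0\le\psi(\xi)\le\xi\log(1/\xi)$ on $[0,1]$. Apply \eqref{ddt} to $g\psi(h)$ and to $h\psi(g)$, noting that $\psi(h(s))=0$ and $\psi(g(t_1))=0$. Letting $\delta\to0$, we find
\begin{align}
\int_s^{t_1}\!\!\int g\frac{|Dh|^2}h&\le\Lambda\int_Sh(t_1)\log\frac1{h(t_1)}\le\Lambda\mu\log\frac1\eps,\label{e1}\\
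\int_s^{t_1}\!\!\int h\frac{|Dg|^2}g&\le\Lambda\int_Eg(s)\log\frac1{g(s)}\le\Lambda\mu\log\frac{|E|}\mu .\label{e2}
\end{align}
The last step is Jensen's inequality. Each quotient is taken to be zero where its denominator vanishes, since the gradient vanishes almost everywhere there.

{\bf Step II: The $G$-function.} Put
\[
G(\xi)=-\log\big(1-(1-\xi)_+^3\big),\qquad\Theta(h)=(\sqrt h-\sqrt\eps)_+^2 .
\]
Then $G\ge0$, $G=0$ on $[1,\infty)$ and $G(\xi)\ge-\log(3\xi)$. Since $e^{-G}$ is concave, $G''\ge G'^2$. The function $\Theta$ is convex, $\Theta\le h$, $\Theta'^2=\Theta/h$, and $\Theta\geq h/4$ when $h\ge4\eps$.

Let $w=G(u+\delta)$ and apply \eqref{ddt} to $g\Theta(h)w$. In the local case we integrate over $\Omega$, which is allowed by (2). The term containing $\Theta''$ has a good sign. Thus
\begin{align*}
\frac d{dt}\int g\Theta w&\le\int\Big(-\Lambda^{-1}g\Theta|Dw|^2+2\Lambda|Dw|\big(g\Theta'|Dh|+\Theta|Dg|\big)\Big)\\
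&\le C\int\Big(g\frac{|Dh|^2}h+h\frac{|Dg|^2}g\Big).
\end{align*}
At time $s$ we have $w=0$ on $E$ and $\Theta=0$ off $E$. Integrate up to $t_1$, use \eqref{e1} and \eqref{e2}, and let $\delta\to0$. We get
\[
\frac\mu4\log\frac1{3\ell}\le C\mu\log\frac{|E|}{\eps\mu},\qquad\text{hence}\qquad|S|\le(3\ell)^{c}\,\frac{|E|}{\eps^2}.
\]

{\bf Step III: Conclusion.} Integrating in $t_1$ gives
\[
\frac{|\{u<\ell\}\cap\B_\rho(z_0)|}{|\B_\rho(z_0)|}\le\frac{2(3\ell)^c|E|}{\eps^2V(z_0,\rho)} .
\]
Choose $\ell$ so that the right side equals $(2C_2)^{-2}$, with $C_2$ from Lemma \ref{sup}. That lemma, applied to $\ell-u$, gives $u\ge\ell/2$ on $\B_{\rho/2}(z_0)$. \fin

\section{Proof of the main results}

\noindent{\bf Proof of Theorem \ref{main}.}

{\bf Part (i).} Let $0\le u\le1$ solve $L_Au=0$ in $\Omega=\B_{3Mr}(z)$, where $M$ is a large constant. Choose $s\in(t-r^2,t-r^2/2)$ so that the $s$-slice of $\B_{Mr}(z)$ has measure at most $2|\B_{Mr}(z)|/r^2$. Split this slice into $E=\{u(s)\ge\frac12\}$ and its complement $E'$.

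For $M$ large, \eqref{tight} gives $P_s\one_E(z)+P_s\one_{E'}(z)\ge\frac34$. Replacing $u$ by $1-u$ and $E$ by $E'$ if necessary, we may assume that $h=P_s\one_E$ satisfies $h(z)\ge\frac38$. By \eqref{mv}, $h\ge\frac14$ on a ball $\B_{cr}(z)$. By \eqref{tight}, $h\le\frac1{16}$ outside $\B_{2Mr}(z)$ up to time $t+r^2$, again for $M$ large.

With $M$ now fixed, $|E|\le CV(z,r)$. Lemma \ref{lower}, applied to $2u$, gives $u\ge c$ on $\B_{cr/2}(z)$. So the oscillation drops by a fixed factor, and iteration gives (Osc). Together with Lemma \ref{sup} this proves \eqref{holder}.

\medskip
{\bf The fundamental solution.} Suppose now that $L_0^*$ has (Osc). Reversing time in (i), we see that $L_A^*$ has (Osc) too. So Lemma \ref{model} applies to $L_A$ and $L_A^*$ for every $A$.

By \eqref{diag}, the value at $z$ of a solution of the forward Cauchy problem is given by a bounded density $k(z;\cdot,s)$ of mass at most one. The backward problem has a density $k^*$ in the same way. By duality,
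\[
\Gamma_A(z,z')=\int k(z;\xi,s)\,k^*(z';\xi,s)\,d\xi
\]
does not depend on $s\in(t',t)$ and is the kernel of both problems. It solves $L_Au=0$ in $z$ and $L_A^*u=0$ in $z'$, and is continuous by \eqref{mv}. Moreover,
\begin{equation}\label{both}
\Gamma_A(z,z')\le C/\max\{V(z,r),V(z',r)\},\qquad r^2=t-t' .
\end{equation}

Let $t_2-t_1=r^2$, $V=\sqrt{V(z_1,r)V(z_2,r)}$ and $\widehat\Gamma_{A_0}(z_2,z_1)\ge\delta$, where $0<\delta\le1$. By \eqref{both}, $\Gamma_{A_0}\le C/V$ on $\B_{r/2}(z_2)\times\B_{r/2}(z_1)$. Using \eqref{mv} in each variable, we get
\begin{equation}\label{near}
\Gamma_{A_0}\ge\frac\delta{2V}\quad\text{on }\B_\rho(z_2)\times\B_\rho(z_1),\qquad\rho=c\delta^{1/\alpha}r .
\end{equation}
By \eqref{both} and \eqref{vol}, the ratio of any two of the numbers $V$, $V(z_i,r)$, $V(z_i,\rho)$ is at most $C\delta^{-C}$.

\medskip
{\bf Part (ii).} Let $u=\Gamma_A(\cdot,z_1)$ and $V_1=V(z_1,\rho)$. Let $c_1$ be small and $c_1\rho^2<s-t_1<2c_1\rho^2$. By \eqref{diag} and \eqref{tight} for $L_A^*$, we have $u(s)\le C/V_1$, and $u(s)$ has mass at least $\frac12$ on the $s$-slice of $\B_\rho(z_1)$. Choose $s$ so that this slice has measure at most $CV_1$. It then contains a set $E$ with
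\[
cV_1\le|E|\le CV_1,\qquad u(s)\ge c/V_1\ \text{ on }E .
\]
By \eqref{near}, $P_s\one_E\ge4\eps$ on $\B_\rho(z_2)$, where $\eps=\delta|E|/(8V)\ge c\delta^C$. The global case of Lemma \ref{lower} gives $V_1u(z_2)\ge c\delta^C$, so $\widehat\Gamma_A(z_2,z_1)\ge c\delta^C$. Since $\widehat\Gamma_{A_0}$ is bounded, this is the lower bound. The upper bound follows by exchanging $A$ and $A_0$, as (i) allows.

\medskip
{\bf Part (iii).} Constants may now depend on $\delta$. By \eqref{tail} and \eqref{both}, $z_2\in\B_{Cr}(z_1)$. Let $\mu$ be the proportion of $\B_\rho(z_1)$ on which $u\ge1$. Some slice $E$ of this set, at a time $s$, has $|E|\ge c\mu V$. Put $h=P_s\one_E$ and $\eps=\delta|E|/(8V)$.

By \eqref{near}, $h\ge4\eps$ on $\B_\rho(z_2)$. By \eqref{tail}, $h\le C|E|/(MV)$ on $\B_{Mr}(z_1)\setminus\B_{Mr/2}(z_1)$ up to time $t_2+\rho^2$. This is at most $\eps$ for a large $M$ that does not depend on $\mu$. Lemma \ref{lower} gives $\inf_{\B_{\rho/2}(z_2)}u\ge c\mu^C$. Applying this to $u/\ell$, we obtain
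\[
\frac{|\{u\ge\ell\}\cap\B_\rho(z_1)|}{|\B_\rho(z_1)|}\le C\Big(\frac1\ell\inf_{\B_{\rho/2}(z_2)}u\Big)^{c},\qquad\ell>0 .
\]
So for a small $p>0$ the $L^p$ mean of $u$ on $\B_\rho(z_1)$ is at most $C\inf_{\B_{\rho/2}(z_2)}u$. Lemma \ref{sup} completes the proof. \fin

\noindent{\bf Proof of Theorem \ref{chain}.}

{\bf Step I: Reduction to a small drift.} Let $\eps>0$ be small. The substitution $x=\lambda\tilde x$ preserves $B$ and multiplies $A$ by $\lambda^{-2}$. For large $\lambda$ it reduces the coefficient of the first term in the sum in \eqref{crit} to $\eps$. After this substitution it suffices, by Theorem \ref{main}, to treat $A_0=I$. The constants below depend on $B$ and $\Lambda$ but not on $\eps$.

Put $R=\sqrt\eps$. Given $z_0$ and $r\le R$, rescale by
\[
t=t_0+r^2\tilde t,\qquad x^j=\gamma_{z_0}^j(t)+r^{2j+1}\tilde x^j .
\]
Dropping tildes on the variables, we obtain the operator
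\begin{equation}\label{zoom}
\partial_t+(Bx+\tilde U)\cdot\nabla-\Delta_{x^0},\qquad|\tilde U(x,t)|\le C\eps(1+|x|).
\end{equation}
In these variables, integral curves starting in a bounded set stay in a bounded set for bounded times. It follows that
\[
\varrho(z,z')=\min\Big\{R,\ \max\big(|t-t'|^{1/2},\|x'-\gamma_z(t')\|,\|x-\gamma_{z'}(t)\|\big)\Big\}
\]
satisfies $({\bf H_3})$, and that $\Cy_{cr}(z)\subset\B_r(z)\subset\Cy_r(z)$.

{\bf Step II: The Cauchy problem.} Let $[f]=\sup|f(x)-f(x')|/\|x-x'\|^{1/2}$. For \eqref{zoom} we have $P_{-1}f(x,0)=\E f(\Xi_x)$, where $\Xi_x$ is the value at $s=1$ of the solution of
\[
d\Xi=-(B\Xi+\tilde U(\Xi,-s))\,ds+\sqrt2\,(dW,0,\dots,0),\qquad\Xi(0)=x .
\]
Gronwall's inequality gives, for $\|x\|\le1$,
\begin{equation}\label{gauss}
\E|\Xi_x-e^{-B}x-\mathcal G|\le C\eps .
\end{equation}
Here $\mathcal G$ is the centred Gaussian vector obtained for $x=0$ and $\tilde U=0$. It is nondegenerate by the rank condition on $B$. Jensen's inequality and the smoothness of its density give
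\[
|P_{-1}f(x,0)-P_{-1}f(0,0)|\le C\big(\eps^{1/(4\kappa+2)}+\|x\|\big)[f].
\]
Choose $\eta$ and then $\eps$ so small that the right side is at most $\frac14\eta^{1/2}[f]$ when $\|x\|=\eta$.

Undo the rescaling, and let $h=P_sf$ with $0\le f\le1$ Lipschitz and compactly supported. Then $J=\sup_{0<t-s\le R^2}(t-s)^{1/4}[h(t)]$ is finite, because $b$ is Lipschitz. Given $x,x'$, put $r=\|x-x'\|/\eta$. If $r^2\le(t-s)/2$, the H\"older quotient of $h(t)$ at $x,x'$ is at most $\frac14[h(t-r^2)]$. Otherwise it is at most $C(t-s)^{-1/4}$. Hence $J\le J/2+C$, so
\begin{equation}\label{sp}
[P_sf(t)]\le C(t-s)^{-1/4},\qquad 0<t-s\le R^2 .
\end{equation}
By approximation this holds for all $f\in L^2$ with $0\le f\le1$.

{\bf Step III: Local solutions.} Let $0\le u\le1$ be a solution for \eqref{zoom} in $\{|x|<2n,\ |t|<2\}$, the scale $r$ being small enough. Put $h=P_{-1}(u(-1)\one_{\{|x|<2n\}})$. For $C$ large, $\psi=n^{-2}e^{C(t+1)}(1+|x|^2)$ is a supersolution. Applying \eqref{ddt} to $(\pm(u-h)-\psi)_+^2$ gives $|u-h|\le\psi$ for $t>-1$.

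By \eqref{sp} and the stochastic representation, $h$ has a fixed modulus of continuity in $(x,t)$ at the origin. Taking $n$ large, we obtain (Osc). The adjoint has the same form after time reversal, so it has (Osc) too.

The density of $\Xi_0$ is $\Gamma_I((0,0),(\cdot,-1))$. By \eqref{mv} and \eqref{both} it is H\"older continuous near $0$, uniformly in $\eps$. By \eqref{gauss}, its value at $0$ is therefore close to that of the density of $\mathcal G$ when $\eps$ is small. Fix such an $\eps$. Then
\[
\widehat\Gamma_I\big(z,(\gamma_z(t-r^2),t-r^2)\big)\ge c ,
\]
and parts (i) and (iii) of Theorem \ref{main} give the result. \fin

\noindent{\bf Proof of Theorem \ref{transport}.}
For $O'\subset O$ we have $N_{O'}\le N_O$ and $|\xi\cdot(b_{O'}-b_O)|\le N_O(\xi)$. Hence $\Cy_\rho(z)\subset\Cy_{2r}(z)$ for $\rho\le r$. Also, $z'\in\Cy_r(z)$ implies $z\in\Cy_{2r}(z')$ and $\Cy_r(z')\subset\Cy_{2r}(z)$. Let $\varrho(z,z')$ be the infimum of the $r\le1$ with $z'\in\Cy_r(z)$ and $z\in\Cy_r(z')$, or $1$ if there is none. This is a quasi-distance whose balls are comparable with the cylinders. The hypothesis on $N_O$ gives $({\bf H_3})$. So (a) and (b) are equivalent by Theorem \ref{main}, and it remains to consider $A=I$.

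Given $O$, translate and rescale $(v,t)$, replace $y$ by $y-tb_O$, and change $y$ linearly using John's theorem. Then $O$ is the unit ball, $b_O=0$, and $N_O(\xi)$ is comparable with $|\xi|$. In particular $|b|\le C$ on $O$. For some $k$, every ball $O'\subset O$ of radius $\rho$ satisfies
\begin{equation}\label{poly}
N_{O'}(\xi)\ge c\rho^k|\xi| .
\end{equation}

{\bf (c) implies (a).} Let $\ell=\tau+\xi\cdot b$, let $\bar\ell$ be its mean on $O'$, and let $\mu=\|\ell\|_{L^\infty(O')}$. By \eqref{poly}, $\mu\ge c\rho^k|(\tau,\xi)|$. Let $S$ be the supremum of $|O'|^{-1}|\int\phi\ell|$ over $\phi\in C_c^1(O')$ with $|\nabla\phi|\le1/\rho$. Condition (c) gives $S\ge c\mu-C|\bar\ell|$. A test function equal to $\delta$ outside a boundary layer of width $2\delta\rho$ gives $S\ge\delta(|\bar\ell|-C\delta\mu)$. For small $\delta$ these two bounds yield $S\ge c\mu$.

Let $u$ be a solution in the normalized cylinder and let $w=\chi u$, with $\chi$ a smooth cut-off function. Then $Yw=\dv_vF+f$. By the usual energy estimate, the $L^2$ norms of $\nabla_vw$, $F$ and $f$ are at most $C\|u\|_2$. Take the Fourier transform in $(t,y)$, test with a nearly optimal $\phi$, and apply Poincar\'e's inequality on $O'$. This gives, with norms in $L^2(O')$,
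\[
\|\hat w\|\le C\rho\|\nabla_v\hat w\|+\frac C{\rho^{k+1}|(\tau,\xi)|}\big(\|\hat F\|+\|\hat f\|\big).
\]
For large frequencies take $\rho=|(\tau,\xi)|^{-1/(k+2)}$ and sum over a cover with bounded overlap. We find that $u$ locally gains $1/(k+2)$ derivatives in $(t,y)$.

The equation commutes with translations in $(t,y)$. So iteration with difference quotients bounds all $(t,y)$ derivatives $u'$ of $u$ locally in $L^\infty_{t,y}L^2_v$. Repeated elliptic estimates for $\Delta_vu'=Yu'$ then bound $\nabla_vu$. Thus $u$ is Lipschitz near the origin, with constant $C\|u\|_2$. The normalized cylinder $\Cy_\theta$ has diameter $O(\theta)$, so (Osc) follows. The same proof applies to the adjoint.

{\bf (a) implies (c).} If (c) fails, there are normalized fields $b_n$ and unit vectors $\xi_n$ with $\xi_n\cdot b_n\to0$ weakly$^*$ in $L^\infty(O)$. For $\lambda>0$ solve
\[
\Delta\phi_n=i\lambda(\xi_n\cdot b_n)\phi_n\ \text{ in }O,\qquad\phi_n=1\ \text{ on }\partial O .
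\]
Since $|\phi_n|^2$ is subharmonic, $|\phi_n|\le1$. Elliptic estimates then give $\phi_n\to1$ uniformly. By \eqref{poly}, the normalized cylinders $\Cy_\theta$ contain a neighbourhood of the origin that does not depend on $n$. For $\lambda$ large, the oscillation there of the solution ${\rm Re}(e^{i\lambda\xi_n\cdot y}\phi_n(v))$ tends to $2$. This contradicts (Osc). \fin

\noindent{\bf Proof of Theorem \ref{counter}.}
The idea is that the associated diffusion stores a sign alternately in $y_1$ and in $y_2$. The matrix $A$ copies the sign from one variable to the other before it is lost.

{\bf Step I: The coefficients.} Let $\rho_j=\exp(-2^j)$ and $\kappa_j=\rho_j^{k+3}$. For $i=1,2$ let $h_i$ be smooth and nondecreasing on $(0,\infty)$ and constant for large $r$, with
\[
h_i=\kappa_j\quad\text{on }[2\rho_j,\rho_{j-2}],\qquad j\ge3,\ j\equiv i\ ({\rm mod}\ 2).
\]
Using a rescaled fixed profile on $[\rho_j,2\rho_j]$, we have $|h_i^{(l)}(r)|\le C_lr^{k+3-l}$ and $h_i(r)\ge cr^{4(k+3)}$ for $r\le1$. Put $q_1=v_2v_3$, $q_2=v_1v_3$, $q_3=v_1v_2$, and
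\[
b_i(v)=-h_i(|v|)\,q_i(v)/|v|^4\quad(i=1,2),\qquad b_3=q_3 .
\]
Then $b\in C^k$. For $|\xi|=1$ and $v=r\omega$ with $|\omega|=1$, we have $\xi\cdot b=\sum c_iq_i(\omega)$ with $\sum|c_i|\ge cr^{4k+10}$. By the Remez inequality for polynomials, the set of $\omega$ with $|\tau+\xi\cdot b|\le\delta$ has measure at most $C\min\{1,(\delta r^{-4k-10})^{\beta_0}\}$, for some $\beta_0>0$. Integration in $r$ gives \eqref{ND}.

Let $\chi:\R\to[-1,1]$ be smooth, with $\chi(\xi)=\pm1$ for $\pm\xi\ge1$. The intervals
\[
I_j=\{s:\ \tfrac34\,2^j\le\log(1/s)<\tfrac32\,2^j\}
\]
partition a right neighbourhood of $0$. For $s\in I_j$ and $i\equiv j$ (mod $2$), put $\sigma(y,s)=\chi(y_i/\kappa_j)$. Let $J$ be the symmetric matrix with $Jv\cdot v=q_1+q_2$. For small $\eps$ define
\[
A=I+\eps\,\sigma(y,-t)J\quad(t<0),\qquad A=I\quad(t\ge0).
\]

{\bf Step II: Two reference processes.} Let $W$ be a Brownian motion in $\R^3$, and put
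\[
v^\pm_s=\sqrt2\,(I\pm\eps J)^{1/2}W_s,\qquad y^\pm_s=-\int_0^sb(v^\pm_{s'})\,ds' .
\]
We claim that, almost surely, $\sigma(y^\pm_s,s)=\pm1$ for all small $s$.

The process $e^{\lambda/2}v^\pm_{e^{-\lambda}}$ is stationary and ergodic, and $\E|v_1^\pm|^{-2}<\infty$. So, almost surely, as $\lambda\to\infty$,
\begin{equation}\label{erg}
\int_{e^{-\lambda}}^1\frac{q_i(v^\pm_s)}{|v^\pm_s|^4}ds=\mu_i^\pm\lambda+o(\lambda),\qquad\int_{e^{-\lambda}}^1\frac{ds}{|v_s^\pm|^2}=\bar\mu^\pm\lambda+o(\lambda).
\end{equation}
Here $\mu_i^\pm$ and $\bar\mu^\pm$ are the expectations of the integrands at $s=1$. Expanding the Gaussian density in $\eps$, and using that $q_1,q_2$ are orthogonal with mean zero on spheres, we get
\[
\mu_i^\pm=\pm\frac\eps4\av_{S^2}q_i^2+O(\eps^2),\qquad i=1,2 .
\]
Hence $\pm\mu_i^\pm>0$. Also $\log|v_s^\pm|/\log s\to\frac12$ almost surely as $s\to0$, by the law of the iterated logarithm and the Dvoretzky--Erd\H os test \cite{DE}.

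Let $s=e^{-\lambda}\in I_j$ and $i\equiv j$. We split the integral defining the $i$-th component of $y_s^\pm$ according to $\lambda'=\log(1/s')$.
\begin{itemize}
\item For $\lambda\le\lambda'\le(1-o(1))2^{j+1}$ we have $h_i(|v^\pm_{s'}|)=\kappa_j$.
\item For $|\lambda'-2^{j+1}|\le o(2^j)$ we have $h_i\le\kappa_j$. By \eqref{erg} this range contributes $o(2^j)\kappa_j$.
\item For larger $\lambda'$ we have $|v_{s'}^\pm|\le\rho_j$, and there $|b_i|\le C\rho_{j+2}^{k+1}\le C\kappa_j$.
\end{itemize}
By \eqref{erg}, this component equals $\kappa_j\big(\mu_i^\pm(2^{j+1}-\lambda)+o(2^j)\big)$. Since $2^{j+1}-\lambda\ge2^{j-1}$, the claim follows.

{\bf Step III: The solution.} Choose $s_0>0$ so that each of the two events
\[
\Omega_\pm=\{\sigma(y_s^\pm,s)=\pm1\ \text{ for }0<s\le s_0\}
\]
has probability at least $\frac34$. For $0<s<s_0$ let $u(v,y,-s)=\E\,\sigma(y_{s_0},s_0)$, where the process solves
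\[
dv_{s'}=\sqrt2\,A(y_{s'},-s')^{1/2}dW_{s'},\qquad dy_{s'}=-b(v_{s'})\,ds'
\]
and starts from $(v,y)$ at time $s$. The variable $y_3$ plays no role. On $[s,s_0]$ the other coefficients are piecewise constant in time and have two bounded continuous space derivatives. By Kolmogorov's backward equation, and because $A$ does not depend on $v$, the function $u$ is a continuous weak solution of \eqref{shear} for $-s_0<t<0$. Also $|u|\le1$.

On $\Omega_\pm$, pathwise uniqueness shows that the process started from $(v_s^\pm,y_s^\pm)$ at time $s$ coincides with $(v^\pm,y^\pm)$ up to time $s_0$. Therefore
\[
\pm\,\E\,u(v_s^\pm,y_s^\pm,-s)\ge\tfrac34-\tfrac14=\tfrac12 .
\]
As $s\to0$ these points tend to the origin. So $\limsup u\ge\frac12$ and $\liminf u\le-\frac12$ there.

Finally, the usual energy estimate gives $\nabla_vu\in L^2_{\rm loc}$ up to $t=0$, and the equation gives a weak limit $u(0)$. Continue $u$ to $t>0$ by Lemma \ref{cauchy}, with $A_0=I$ and data $u(0)$ restricted to the unit ball. The result is a bounded weak solution in a neighbourhood of the origin. \fin

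\section{Appendix: the chain rule and the Cauchy problem}

\noindent{\it Proof of Lemma \ref{rule}.} In case (a) of $({\bf H_2})$ we mollify in $x$. By Friedrichs' lemma, the commutator of a mollifier with a first order operator with Lipschitz coefficients tends to zero strongly on $L^2_{\rm loc}$. In case (b) we mollify in $(y,t)$, which commutes with $Y$ and $D$. In both cases $u_i^\eps\in H^1_{\rm loc}$, and
\[
Du_i^\eps\to Du_i,\qquad Yu_i^\eps+D^*F_i^\eps\to f_i\qquad\text{in }L^2_{\rm loc}.
\]
For the mollified functions, \eqref{local} is the ordinary chain rule, and it passes to the limit. Applied to $(u_i^\eps-u_i^{\eps'})^2$ and tested with a cut-off function, it shows that $u_i^\eps$ converges in $L^2$ locally uniformly in time.

Since $\dv b=0$, integration of \eqref{local} gives \eqref{ddt} in the compactly supported case. In the global case we test with $\chi_n=\chi(x/n)$ under (a). Under (b) we take $\chi_n=\chi(v/n)\chi(y/n')$, where $n'=n+\sup_{|v|\le2n}|b|$. Here $\chi$ is a standard cut-off function. Then $Y\chi_n$ and $D\chi_n$ are uniformly bounded and vanish for $|x|\le n$, so the errors tend to zero. \fin

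\noindent{\it Proof of Lemma \ref{cauchy}.} Solve $L_0h=\eps\Delta h$ in $\{|x|<1/\eps\}$ with zero boundary values, and pass to a weak limit using the energy inequality. The limit is weakly continuous in time and satisfies $\|h(t)\|_2\le\|f\|_2$, so it attains $f$ strongly. Lemma \ref{rule} gives continuity at later times.

Formula \eqref{ddt} for $h^2$, $h_-^2$ and $(h-k)_+^2$ gives uniqueness, positivity and the $L^\infty$ bound. The backward problem is treated in the same way. Formula \eqref{ddt} for the product of a forward and a backward solution gives duality, and hence the $L^1$ bound. Duhamel's formula follows by superposition. \fin

\end{document}
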